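\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\tr}{\mathop{\rm tr}}
\newcommand{\p}{\noindent{\em Proof}. }
\newcommand{\e}{\hfill$\Box$\medskip}
\title{Isospectral metrics on the two-torus and Fourier integral equivalence of Laplacians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Let $M=\R^2/\Gamma$, where $\Gamma$ is the lattice generated by $(0,2\pi)$ and $(L,\tau)$, $L>0$. A smooth positive $L$-periodic function $f$ defines a metric
$$
g_f=dx^2+f(x)^2dy^2
$$
on $M$. The circles $x={\rm const}$ form a Riemannian foliation, for which $g_f$ is bundle-like. Every flat two-torus is homothetic to one of these surfaces with $f=1$. Two metrics are called isospectral if their Laplacians on functions have the same eigenvalues, with multiplicities.

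Non-isometric isospectral metrics are known on closed orientable surfaces of every genus at least two, through the work of Vign\'eras \cite{V}, Sunada \cite{Su}, Buser \cite{Bu}, Brooks and Tse \cite{BT}, and Barden and Kang \cite{BK}. To my knowledge, the case of genus one has remained open. The results available for surfaces of revolution are rigidity theorems \cite{BH,Z98}.

The known isospectral surfaces also have a common Riemannian covering. Whether isospectral manifolds must have one is asked, for instance, in \cite{Z92}. Gordon \cite{G} gave counterexamples, and Schueth \cite{Sch} lowered their dimension to four; see \cite{LSS} for the state of the question in lower dimensions. Our first theorem settles the case of genus one and answers the covering question for surfaces.

\begin{thm}\label{A}
Let $g_0$ be a flat metric on the two-torus or on the Klein bottle, and let $N\geq2$. Every $C^\infty$ neighborhood of $g_0$ contains $N$ mutually isospectral metrics whose universal Riemannian coverings are pairwise non-isometric. These metrics are conformally equivalent to each other. On the torus, they remain isospectral after twisting by any flat Hermitian line bundle.
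\end{thm}

In particular, the size of an isospectral set of surfaces admits no bound in terms of the genus.

The main result concerns a much stronger equivalence. Weinstein \cite{W} used Fourier integral operators to compare the spectra of metrics with conjugate geodesic flows. Zelditch \cite{Z92} studied the covering question for Laplacians intertwined by a unitary Fourier integral operator, and answered it affirmatively for negatively curved surfaces. He had to allow multivalued canonical relations, since these occur in Sunada's construction. We show that, without a curvature assumption, the answer is negative even when the canonical relation is a graph.

\begin{thm}\label{B}
There exist smooth metrics $g^-,g^+$ on the two-torus $M$, with non-isometric universal Riemannian coverings, and a unitary operator $U:L^2(M,g^-)\to L^2(M,g^+)$ such that:

(1) $U\Delta^-=\Delta^+U$, where $\Delta^\pm$ is the Laplacian of $g^\pm$;

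(2) $U$ is a Fourier integral operator of order zero, associated with the graph of a homogeneous symplectomorphism $\chi$ of $T^*M\setminus0$ isotopic to the identity.
\end{thm}

The identity in (1) is exact, with no smoothing remainder. Egorov's theorem gives the following consequence.

\begin{cor}
The metrics $g^\pm$ are isospectral, and $\chi$ is a smooth, time preserving, symplectic conjugacy between their geodesic flows. Conjugation by $U$ preserves the algebra $\Psi^0(M)$ of pseudodifferential operators and takes $e^{it\sqrt{\Delta^-}}$ to $e^{it\sqrt{\Delta^+}}$.
\end{cor}

Thus the spectrum and the geodesic flow together do not determine a surface. Neither does the unitary equivalence class of the pair $(\Psi^0(M),e^{it\sqrt\Delta})$, from which Connes \cite{C} builds the noncommutative geodesic flow.

The approach has a parallel in Kordyukov's paper \cite{K}. There the transversal part of wave propagation on a Riemannian foliation is isolated. Spectral information is read from its traces against the holonomy, and dynamical information from an Egorov theorem. Here, in codimension one, after a Fourier expansion along the leaves, propagation across a strip is a $2\times2$ matrix. The spectrum sees only the trace of the product of these matrices around the leaf space. This trace does not change when several identical bumps in a flat torus are each reflected in place.

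The algebra behind the last assertion is the reversal identity for traces of words in two elements of $SL_2$. Such trace identities were studied by Horowitz \cite{H} and applied to length spectra by Randol \cite{R}. The arrangements of bumps are the usual homometric sets \cite{RS}. Rearranging the profile of a surface of revolution is a known source of conjugate geodesic flows, cf.\ Croke and Kleiner \cite{CK}. Guillemin and Hezari \cite{GH} reflected a bump to obtain potentials whose semiclassical spectra agree to infinite order.

Section~\ref{prop} contains the trace identity, and Section~\ref{fam} derives Theorem~\ref{A} from it.

In Section~\ref{eg}, we construct a Fourier integral operator that intertwines the two Laplacians modulo smoothing operators.

In Section~\ref{exact}, we correct it to an exact intertwiner and prove Theorem~\ref{B}. The difficulty is that eigenvalues may lie closer together than any power of their size.

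Section~\ref{gaps} proves a technical result on the basic spectrum which is used in Section~\ref{exact}.

\section{The transversal propagator}\label{prop}

Multiplication by $f^{1/2}$ takes the Laplacian of $g_f$ to the operator
$$
P_f=D_x^2+f^{-2}D_y^2+W,\qquad W=(f^{1/2})''/f^{1/2},\qquad D=-i\partial,
$$
in $L^2(M,dx\,dy)$. A function $w(x)e^{imy}$, $m\in\Z$, is said to have weight $m$, and we identify it with $w$. It is an eigenfunction with eigenvalue $E$ if and only if
\begin{equation}\label{ode}
w''=(m^2f^{-2}+W-E)\,w
\end{equation}
and $w(x+L)=e^{-im\tau}w(x)$.

The {\em propagator} over an interval maps the Cauchy data $(w,w')$ of a solution of (\ref{ode}) at the left end to those at the right end. It has determinant one. Let ${\cal D}_f(E,m)$ be the trace of the monodromy, that is, of the propagator over a period. We use the following facts of Floquet theory \cite{E}, valid for every real $m$.

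\medskip
(F1) For $|z|=1$, the eigenvalues of (\ref{ode}) with $w(x+L)=zw(x)$ are the zeros of ${\cal D}_f(\cdot,m)-z-z^{-1}$, with multiplicities. They are simple if $z\neq\pm1$.

(F2) If $E$ is real and $|{\cal D}_f(E,m)|<2$, then $\partial_E{\cal D}_f(E,m)\neq0$.

(F3) Let $E_0<E_1\leq E_2<E_3\leq\dots$ be the periodic eigenvalues. On any interval of length $L$, the Dirichlet eigenvalue of index $2n$ (counted from $1$) and the Neumann eigenvalue of index $2n$ (counted from $0$) lie in $[E_{2n-1},E_{2n}]$.

\begin{prop}\label{flip}
Let $\beta$ be a real smooth function supported in $[-\ell,\ell]$. Let $S\subset\R$ be an $L$-periodic set whose points are more than $2\ell$ apart. Put
$$
f(x)=\exp\sum_{s\in S}\beta(x-s),\qquad f^\vee(x)=\exp\sum_{s\in S}\beta(s-x).
$$

(1) ${\cal D}_f(E,m)={\cal D}_{f^\vee}(E,m)$ for all $E\in\C$ and $m\in\R$.

(2) Suppose that $m^2-E=\kappa^2$ with $\kappa>0$, and that $|{\cal D}_f(E,m)|<2$. Then there are nonzero constants $c_+,c_-$ with the following property. For each solution $w$ of (\ref{ode}) for $f$, there is a solution $w^\vee$ for $f^\vee$ such that
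$$
w^\vee\pm(w^\vee)'/\kappa=c_\pm(w\pm w'/\kappa)\quad\mbox{outside }S+(-\ell,\ell).
$$
\end{prop}

\p Write $m^2-E=\kappa^2$. By continuity we may assume $\kappa\neq0$. Use $w\pm w'/\kappa$ as coordinates on Cauchy data. The propagator over an interval of length $t$ on which $f=1$ is then ${\rm diag}(e^{\kappa t},e^{-\kappa t})$.

The reflection $x\mapsto-x$ interchanges the two coordinates and the two ends of $[-\ell,\ell]$. Let $\sigma$ be the matrix interchanging the coordinates. The propagators across a bump and across its mirror image are therefore
$$
X=\begin{pmatrix}a&b\\c&d\end{pmatrix},\qquad
X^\vee=\sigma X^{-1}\sigma=\begin{pmatrix}a&-c\\-b&d\end{pmatrix}.
$$
The matrix $G={\rm diag}(c,-b)$ satisfies $GX=X^\vee G$ and commutes with all the flat propagators. If $bc\neq0$, it conjugates the two monodromies factor by factor, which proves (1) and (2).

If $bc=0$, both monodromies are triangular with the same diagonal, which proves (1). This case does not occur in (2), because a real triangular matrix of determinant one has trace of modulus at least $2$.\e

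\section{Isospectral families}\label{fam}

\begin{lem}\label{iso}
Let $f_1,f_2\geq1$ be nonconstant and $L$-periodic, each equal to $1$ on some interval. If $(\R^2,g_{f_1})$ and $(\R^2,g_{f_2})$ are isometric, then $f_1(x)=f_2(\pm x+c)$ for some sign and some constant $c$.
\end{lem}

\p The curvature $K_i=-f_i''/f_i$ is a nonconstant function of $x$. The lines $y={\rm const}$ are geodesics with arclength parameter $x$, and they are tangent to $\nabla K_i$ where $\nabla K_i\neq0$. So an isometry takes such a line to another one, and $K_1(x)=K_2(\pm x+c)$ for all $x$.

Thus $f_1$ and $h=f_2(\pm\cdot+c)$ are positive periodic solutions of $u''+K_1u=0$. Their Wronskian $f_1^2(h/f_1)'$ is constant, and it vanishes because $h/f_1$ is periodic. Both functions have minimum $1$, so $h=f_1$.\e

\noindent{\em Proof of Theorem~\ref{A}}. Choose $n$ with $2^n\geq N$ and put $a=7^{-n-1}L$. Take a smooth function $\beta\geq0$, not even, with $\{\beta>0\}=(-a,a)$. For $\epsilon=(\epsilon_0,\dots,\epsilon_n)\in\{\pm1\}^{n+1}$, put
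$$
T_\epsilon=\Big\{a\sum_{j=1}^n\epsilon_jd_j7^j:\ d_j\in\{0,1,3\}\Big\},\qquad
f_\epsilon(x)=\exp\sum_{s\in T_\epsilon+L\Z}\beta(\epsilon_0(x-s)).
$$

Fix $0\leq j\leq n$ and sum first over $d_1,\dots,d_j$. This gives a function $\beta_j$ supported in an interval of length at most $a(2+3(7+\dots+7^j))<7^{j+1}a$. The function $\log f_\epsilon$ is a sum of translates of $\beta_j$ by distinct multiples of $7^{j+1}a$. Replacing $\beta_j(x)$ by $\beta_j(-x)$ changes the signs $\epsilon_0,\dots,\epsilon_j$. By Proposition~\ref{flip} and translation invariance, it does not change ${\cal D}_{f_\epsilon}$. These sign changes generate $\{\pm1\}^{n+1}$, so ${\cal D}_{f_\epsilon}$ is independent of $\epsilon$.

By (F1), the tori $(M,g_{f_\epsilon})$ are isospectral. Twisting by a flat line bundle only shifts the weights $m$ and changes the multipliers $z$, so (F1) covers this case too.

A flat Klein bottle is homothetic to the quotient of $\R^2$ by $(x,y)\mapsto(x,y+2\pi)$ and $(x,y)\mapsto(x+L,-y)$. The metrics $g_{f_\epsilon}$ descend to it. The eigenfunctions are $w(x)\cos my$ with $w$ periodic and $w(x)\sin my$ with $w$ antiperiodic, and (F1) applies again.

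In the coordinate $u=\int dx/f$, we have $g_f=f^2(du^2+dy^2)$. The period $\int_0^Ldx/f_\epsilon$ is independent of $\epsilon$, so the metrics are conformally equivalent. They tend to the flat metric as $\beta\to0$ in $C^\infty$.

Finally, consider the $2^n$ metrics with $\epsilon_0=1$, and suppose that $f_\epsilon(x)=f_{\epsilon'}(\pm x+c)$. The minus sign is excluded because $\beta$ is not even. Since $T_\epsilon$ and $T_{\epsilon'}$ have diameter less than $L/2$, they are translates of each other. The set $a^{-1}(T_\epsilon-\min T_\epsilon)$ consists of the sums $\sum d_j7^j$ with $d_j\in\{0,1,3\}$ if $\epsilon_j=1$, and $d_j\in\{0,2,3\}$ if $\epsilon_j=-1$. It contains $7^j$ exactly when $\epsilon_j=1$. Hence $\epsilon=\epsilon'$, and Lemma~\ref{iso} finishes the proof.\e

\section{An Egorov type construction}\label{eg}

We now define the metrics of Theorem~\ref{B}. Let $\beta_0$ be a smooth even function, vanishing for $|x|\geq1$, with $x\beta_0'(x)<0$ for $0<|x|<1$. Let $c\not\equiv0$ be a smooth even function with compact support in $1/4<|x|<3/4$ and $|c'|<1$. For $-1\leq t\leq1$, define $\beta_t$ by
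$$
\beta_t(x+tc(x))=\beta_0(x).
$$
Then $x\beta_t'(x)<0$ for $0<|x|<1$, and $\beta_{-t}(x)=\beta_t(-x)$. The function $\beta_1$ is not even. Since $c'$ is odd, a change of variables shows that
\begin{equation}\label{equi}
\int_{-1}^1\phi(\beta_t(x))\,dx\quad\mbox{is independent of $t$ for every continuous $\phi$.}
\end{equation}
Put
$$
L=22,\quad\tau=\pi\sqrt2,\quad(s_1,s_2,s_3)=(0,6,13),\quad s_{j+3}=s_j+L,
$$
$$
f^\pm(x)=\exp\sum_j\beta_{\pm1}(x-s_j),\qquad g^\pm=g_{f^\pm},\qquad P^\pm=P_{f^\pm}.
$$
By Proposition~\ref{flip}, $P^+$ and $P^-$ have the same spectrum in each weight. No translation takes $f^-$ to $f^+$, because $\beta_1\neq\beta_{-1}$. No reflection does, because the cyclic sequence of spacings $(6,7,9)$ differs from its reverse. By Lemma~\ref{iso}, the universal coverings are not isometric.

We first work with a single bump, on the torus $M_0=(\R/6\Z)\times(\R/2\pi\Z)$, with $|x|\leq3$. Write $f_t=e^{\beta_t}$ and $P_t=P_{f_t}$. The principal symbol of $P_t$ is $H_t=\xi^2+f_t^{-2}\eta^2$. Put $r_0=f_0(1/4)^2$ and
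$$
\Omega_t=\{|x|\leq3/4,\ \eta^2\leq r_0H_t\}\subset T^*M_0\setminus0.
$$
This closed conic set contains all covectors over $1/4\leq|x|\leq3/4$. It does not meet $\{x=\xi=0\}$. We write $\{H,b\}$ for the derivative of $b$ along the Hamiltonian flow of $H$.

\begin{lem}\label{transport}
Let $r$ be a real smooth function on $T^*M_0\setminus0$, homogeneous of degree $k$, independent of $y$, even in $\xi$ and supported in $\Omega_t$. Suppose that
\begin{equation}\label{avg}
\int r\,(\partial_E\psi)(H_t,\eta)\,dx\,d\xi\,d\eta=0
\quad\mbox{for all }\psi(E,\eta)\in C_c^\infty((0,\infty)\times\R).
\end{equation}
Then $r=\{H_t,b\}$, where $b$ is real, smooth, homogeneous of degree $k-1$, independent of $y$, odd in $\xi$ and supported in $\Omega_t$. If $r$ depends smoothly on $t$, so does $b$.
\end{lem}

\p For $E>0$, the set $\{x\in[-1,1]:f_t^{-2}\eta^2\leq E\}$ is empty or an interval $[x_-,x_+]$. On this interval put $\xi(x)=(E-f_t^{-2}\eta^2)^{1/2}$ and
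$$
I(x,E,\eta)=\int_{x_-}^x r(x',\xi(x'),\eta)\,\frac{dx'}{2\xi(x')},\qquad I(E,\eta)=I(x_+,E,\eta).
$$
Both are zero when $\eta^2>r_0E$. They are integrals of $r$ in time along a trajectory of $H_t$. A trajectory meeting $\Omega_t$, followed in either direction, crosses transversally either $\{|x|=7/8\}$, or $\{\xi=0\}$ at a point with $0<|x|<1$. The integration may be stopped at these crossings. Hence $I(E,\eta)$ is smooth, and so is $I(x,E,\eta)$ where $\xi(x)>0$.

The integral in (\ref{avg}) equals $2\int I\,\partial_E\psi\,dE\,d\eta$. So $I(E,\eta)$ does not depend on $E$. It vanishes for small $E$ if $\eta\neq0$, and therefore it vanishes identically.

Define $b={\rm sgn}(\xi)\,I(x,H_t,\eta)$ for $|x|\leq1$, and $b=0$ elsewhere. Since $I(E,\eta)=0$, the lower limit $x_-$ may be replaced by $x_+$. It follows that $b$ is supported in $\Omega_t$. Near a point of $\Omega_t$ with $\xi=0$, the flow is transversal to $\{\xi=0\}$. As $r$ is even in $\xi$, the function $b$ coincides there with the solution of $\{H_t,b\}=r$ that vanishes on this hypersurface. So $b$ is smooth there too. The other assertions follow from the formula for $b$.\e

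The next lemma will provide the condition (\ref{avg}) at all lower orders.

\begin{lem}\label{trace}
Let $R$ be a symmetric classical pseudodifferential operator of order $k\leq1$ on $M_0$, commuting with $D_y$. Suppose that $P_t+R$ is conjugate to $P_t$ by a unitary operator commuting with $D_y$. Then the principal symbol $r$ of $R$ satisfies (\ref{avg}).
\end{lem}

\p It is enough to treat $\psi(E,\eta)=\psi_1(E)\psi_2(\eta)$. The operators $Q_s=P_t+sR$, $0\leq s\leq1$, are elliptic and self-adjoint, and they commute with $D_y$. By assumption, $\tr\psi(h^2Q_s,hD_y)$ has the same value at $s=0$ and $s=1$. Hence
$$
\int_0^1\tr\big[R\,(\partial_E\psi)(h^2Q_s,hD_y)\big]\,ds=0,\qquad h>0.
$$
By the semiclassical functional calculus \cite[Chapter 14]{Zw}, $(\partial_E\psi)(h^2Q_s,hD_y)$ is a semiclassical pseudodifferential operator with principal symbol $(\partial_E\psi)(H_t,\eta)$, microlocalized in a compact subset of $T^*M_0\setminus0$. So, uniformly in $s$, the trace under the integral is
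$$
(2\pi)^{-1}h^{-2-k}\Big(\int r\,(\partial_E\psi)(H_t,\eta)\,dx\,d\xi\,d\eta+O(h)\Big).
$$
Letting $h\to0$ gives (\ref{avg}).\e

Let $J$ be the antiunitary involution $(Ju)(x,y)=\overline{u(x,-y)}$. It commutes with $P_t$, and it acts on symbols by $a(x,\xi,\eta)\mapsto\overline{a(x,-\xi,\eta)}$.

\begin{defn}
A classical pseudodifferential operator $B$ on $M_0$ is {\bf admissible} if it is symmetric, commutes with $D_y$, anticommutes with $J$, and has kernel supported in $\{|x|,|x'|\leq7/8\}$.
\end{defn}

Each function $b$ given by Lemma~\ref{transport} is the principal symbol of an admissible operator with microsupport in $\Omega_t$. To obtain one, quantize $b$, multiply on both sides by a cutoff in $x$, and average over the required symmetries. Asymptotic sums of admissible operators can be made admissible in the same way.

\begin{prop}\label{local}
There is a unitary Fourier integral operator $F$ on $M_0$ such that $FP_{-1}-P_1F$ is smoothing. It commutes with $D_y$, and the kernel of $F-I$ is supported in $\{|x|,|x'|\leq7/8\}$. Its canonical transformation is the end point of a homogeneous Hamiltonian isotopy supported in $|x|\leq3/4$.
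\end{prop}

\p The function $r_t=-\partial_tH_t$ is even in $\xi$ and supported in $\Omega_t$. By (\ref{equi}), $\int\psi(H_t,\eta)\,dx\,d\xi\,d\eta$ is independent of $t$, so $r_t$ satisfies (\ref{avg}). Lemma~\ref{transport} gives $b_t$ of degree one with
$$
\partial_tH_t+\{H_t,b_t\}=0.
$$
Let $B_t$ be a smooth family of admissible quantizations of $b_t$, and solve $\partial_tV_t=iB_tV_t$, $V_{-1}=I$. The propagator of a symmetric first order operator is a unitary Fourier integral operator associated with the Hamiltonian isotopy of its symbol \cite[Chapter VIII]{T}. Here the isotopy $\chi_t$ preserves $\eta$, is the identity for $|x|>3/4$, and satisfies $H_t\circ\chi_t=H_{-1}$. Thus $\chi_t(\Omega_{-1})=\Omega_t$. We have
$$
V_1^*P_1V_1=P_{-1}+R_0,\qquad R_0=\int_{-1}^1V_t^*\big(\partial_tP_t+i[P_t,B_t]\big)V_t\,dt.
$$
By Egorov's theorem, $R_0$ is a classical pseudodifferential operator of order one with microsupport in $\Omega_{-1}$.

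Suppose inductively that, for some $k\geq0$ and some admissible $A$ of order zero with microsupport in $\Omega_{-1}$,
$$
e^{-iA}V_1^*P_1V_1e^{iA}=P_{-1}+R_k,
$$
where $R_k$ has order $1-k$ and microsupport in $\Omega_{-1}$. For $k=0$, take $A=0$. The operator $R_k$ is symmetric and commutes with $J$ and $D_y$. So its principal symbol $r$ is real, even in $\xi$ and independent of $y$.

The reflection $x\mapsto-x$ conjugates $P_1$ to $P_{-1}$ and commutes with $D_y$. Hence Lemma~\ref{trace} applies to $R_k$. Solve $\{H_{-1},b\}=-r$ by Lemma~\ref{transport}, and let $A_k$ be an admissible quantization of $b$. It has order $-k$. Replacing $A$ by $A+A_k$ changes $R_k$ by $i[P_{-1},A_k]$ modulo operators of order $-k$. This cancels the principal symbol of $R_k$ and keeps the microsupport in $\Omega_{-1}$, which completes the induction.

Take an admissible $A\sim\sum A_k$ and put $F=V_1e^{iA}$. The support condition on $F-I$ follows from those on $B_t$ and $A$.\e

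The three strips $|x-s_j|\leq2$ in $M$ are disjoint. Let $V$ act as $F$ on each of them, and as the identity elsewhere. Then $V$ is a unitary Fourier integral operator in $L^2(M,dx\,dy)$, associated with a canonical transformation $\chi$ isotopic to the identity. It preserves weights, and
\begin{equation}\label{approx}
VP^--P^+V\quad\mbox{is smoothing.}
\end{equation}

\section{The exact intertwiner}\label{exact}

Weight zero corresponds to basic functions, and it requires a special choice of $\beta_0$. Let $E_0<E_1\leq E_2<\dots$ be the common spectrum of $P^\pm$ in weight zero. Let $X^\pm(E)$ be the propagator, in the coordinates $(w,w')$, across one bump of $f^\pm$ for $m=0$. The following statement is proved in Section~\ref{gaps}.

\begin{prop}\label{gap}
One can choose $\beta_0$ and a sequence $0<\delta_n=O(n^{-\infty})$ such that, for all large $n$,
$$
E_{2n}-E_{2n-1}\geq\delta_n,\qquad
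\|X^+(E)-X^-(E)\|\leq\delta_n^2\quad\mbox{for }E=E_{2n-1},E_{2n}.
$$
\end{prop}

Fix such a $\beta_0$ and the corresponding operator $V$. By (F1) and the irrationality of $\tau/\pi$, all but finitely many joint eigenspaces of $P^\pm$ and $D_y$ are lines. For such a joint eigenvalue $(E,m)$, let $w^\pm$ be normalized eigenfunctions, and put
$$
\lambda=E+2,\qquad v=Vw^-.
$$
The quadratic form of the Laplacian gives $E\geq m^2\min(f^\pm)^{-2}$. By (\ref{approx}), $v$ satisfies (\ref{ode}) for $f^+$ with an error that is uniformly $O(\lambda^{-\infty})$.

Below, $\lambda$ is large, and $C$ denotes constants depending only on $g^\pm$ and $V$. We write $O_*(a)$ for a quantity bounded by $\lambda^Ca+O(\lambda^{-\infty})$. By the equation and the Sobolev inequality, the Cauchy data of $w^\pm$ and $v$ are $O_*(1)$ at every point.

\begin{lem}\label{growth}
Let $f=f^\pm$, $|E'-E|\leq1$ and $1\leq\rho\leq\lambda$. Suppose that $m^2f^{-2}-E'\leq\rho^2$ on an interval of length $l\leq L$. Then the propagator of (\ref{ode}) at energy $E'$ over this interval, and its inverse, have norm at most $\lambda^Ce^{\rho l}$.
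\end{lem}

\p Put $\omega=(2\rho^2+E'-m^2f^{-2})^{1/2}\geq\rho$ and $N=\omega^2|w|^2+|w'|^2$. Then
$$
N'=2\omega\omega'|w|^2+2(2\rho^2+W)\,{\rm Re}(w\overline{w'}),\qquad
|N'|\leq(2|\omega'|/\omega+2\rho+\|W\|_\infty)N.
$$
The function $\omega$ has a bounded number of intervals of monotonicity, and $1\leq\omega\leq\lambda^C$. So $\int|\omega'|/\omega\leq C\log\lambda$, and Gronwall's inequality applies.\e

\begin{prop}\label{match}
The $L^2$ distance from $v$ to the line $\C w^+$ is $O(\lambda^{-\infty})$, uniformly in $m$.
\end{prop}

\p Fix a large number $A$. There are three cases.

\medskip
{\em Case 1: $m=0$.} Then $E=E_{2n-1}$ or $E_{2n}$, with $n$ comparable to $\lambda^{1/2}$. By Lemma~\ref{growth}, all propagators within a period are $O_*(1)$. So the monodromies for $f^+$ and $f^-$, based at $x=-2$, differ by at most $\lambda^C\delta_n^2$.

Let $u$ be the exact solution for $f^+$ on $[-2,L-2]$ with the same Cauchy data as $w^-$ at $-2$. Its data at the two ends differ by at most $\lambda^C\delta_n^2$. Correcting $u$ near the right end by a function of this size in $C^2$, we get a periodic $H^2$ function $\tilde u$ with $\|(P^+-E)\tilde u\|\leq\lambda^C\delta_n^2$. For large $n$, the other eigenvalues of weight zero are at distance at least $\delta_n$ from $E$. Hence $u$ is within $\lambda^C\delta_n=O(\lambda^{-\infty})$ of $\C w^+$.

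Since $v=w^-$ near $x=-2$, Duhamel's formula gives $v-u=O(\lambda^{-\infty})$.

\medskip
{\em Case 2: $m\neq0$ and $m^2-E\leq(A\log\lambda)^2$.} Since $f^+\geq1$, Lemma~\ref{growth} applies on a whole period with $\rho=A\log\lambda+1$. With Duhamel's formula, it gives
$$
|\partial_E{\cal D}_{f^+}(E',m)|\leq\lambda^{C(A)},\qquad|E'-E|\leq1.
$$
At the eigenvalues of weight $m$, we have ${\cal D}_{f^+}=2\cos m\tau$. By (F2) and Rolle's theorem, $|{\cal D}_{f^+}|\geq2$ somewhere between any two of them. Also $1-|\cos m\tau|\geq(Cm^2)^{-1}$, because ${\rm dist}(m\sqrt2,\Z)\geq(4|m|)^{-1}$. So the other eigenvalues of weight $m$ are at distance at least $\lambda^{-C'(A)}$ from $E$. As $(P^+-E)v=O(\lambda^{-\infty})$, the distance from $v$ to $\C w^+$ is $O(\lambda^{-\infty})$.

\medskip
{\em Case 3: $m^2-E=\kappa^2$ with $\kappa>A\log\lambda$.} Here the eigenfunctions are concentrated in the three bumps, and the eigenvalues may be exponentially close. We first show that $w^+$ and $w^-$ are distributed among the bumps in the same proportions.

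The flat interval $[s_j+1,s_{j+1}-1]$ has length at least $4$. On it,
$$
w^\pm=a_j^\pm e^{-\kappa(x-s_j-1)}+b_j^\pm e^{-\kappa(s_{j+1}-1-x)},\qquad a_j^\pm,\,b_j^\pm=O_*(1).
$$
So the Cauchy data of $w^\pm$, and therefore those of $v$, are $O_*(e^{-\kappa})$ outside the intervals $|x-s_j|<2$.

For $j=1,2,3$ and $|x|\leq2$, put $w_j^\pm(x)=w^\pm(s_j+x)$ and $v_j(x)=v(s_j+x)$. Let $\psi^\pm$ be the solution of (\ref{ode}) for the single bump $\beta_{\pm1}$ that equals $e^{-\kappa(x-1)}$ for $x\geq1$. The solution $w_j^\pm-a_j^\pm\psi^\pm$ has Cauchy data at $x=1$ bounded by $\lambda^Ce^{-4\kappa}$. By Lemma~\ref{growth} with $\rho=\kappa$ and $l\leq3$,
$$
w_j^\pm=a_j^\pm\psi^\pm+O_*(e^{-\kappa})\quad\mbox{on }[-2,2].
$$

We have $m\neq0$, so $|{\cal D}_{f^-}(E,m)|<2$. Proposition~\ref{flip}(2) takes $w^-$ to a nonzero solution for $f^+$ with the same multiplier, that is, to a multiple of $w^+$. Consequently the vectors $(a_1^+,a_2^+,a_3^+)$ and $(a_1^-,a_2^-,a_3^-)$ are exactly proportional. They are nonzero for large $A$, since $w^\pm$ are normalized.

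Choose $i$ with $|a_i^-|$ maximal and put $\theta_j=a_j^-/a_i^-$. The operator $V$ acts on all three strips by the same unitary operator $F$. Therefore, in $L^2(-2,2)$,
\begin{equation}\label{ratio}
w_j^+=\theta_jw_i^++O_*(e^{-\kappa}),\qquad v_j=\theta_jv_i+O_*(e^{-\kappa}),\qquad|\theta_j|\leq1.
\end{equation}
In particular, $\|w_i^+\|\geq1/2$.

It remains to compare $v_i$ with $w_i^+$. Let $q=m^2f_1^{-2}+W-E$ be the coefficient of (\ref{ode}) for the bump $\beta_1$. The set
$$
Z=\{x\in[-2,2]:m^2f_1^{-2}\leq E+\|W\|_\infty\}
$$
is an interval containing $0$. On $Z$, the propagators are $O_*(1)$ by Lemma~\ref{growth}. Off $Z$, we have $q>0$, and the maximum principle applies. So every smooth $u$ on $[-2,2]$ satisfies
\begin{equation}\label{max}
\sup|u|\leq\lambda^C\big(|u(0)|+|u'(0)|+|u(-2)|+|u(2)|+\sup|u''-qu|\big).
\end{equation}
Taking $u=w_i^+$, we see that, for large $A$, the Cauchy data of $w_i^+$ at $0$ have norm at least $\lambda^{-C}$.

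The Wronskian of $v_i$ and $w_i^+$ is $O_*(e^{-\kappa})$ at $x=-2$, and its derivative is $O(\lambda^{-\infty})$. So it is $O_*(e^{-\kappa})$ at $0$. Hence there is a number $\alpha=O_*(1)$ such that $v_i-\alpha w_i^+$ has Cauchy data $O_*(e^{-\kappa})$ at $0$. By (\ref{max}), $v_i-\alpha w_i^+=O_*(e^{-\kappa})$ on $[-2,2]$. With (\ref{ratio}), this gives
$$
\|v-\alpha w^+\|\leq\lambda^{C-A}+O(\lambda^{-\infty}).
$$
The constant $C$ does not depend on $A$. Since $A$ is arbitrary, the three cases together prove the proposition.\e

\noindent{\em Proof of Theorem~\ref{B}}. Since $\|v\|=1$, Proposition~\ref{match} allows us to choose the phase of each $w^+$ so that $\|Vw^--w^+\|=O(\lambda^{-\infty})$. Define $Uw^-=w^+$. On the finitely many remaining joint eigenspaces, let $U$ be any unitary map onto the corresponding eigenspace of $P^+$. Then $U$ is unitary, and $UP^-=P^+U$.

Each Sobolev norm of $(U-V)w^-$ on $M$ is bounded by a power of $\lambda$. By interpolation with the $L^2$ estimate, each of these norms is $O(\lambda^{-\infty})$. By Weyl's law, the eigenfunction expansion of the kernel of $U-V$ converges in $C^\infty(M\times M)$. So $U-V$ is smoothing, and $U$ is a Fourier integral operator associated with the graph of $\chi$. The operator $(f^+)^{-1/2}U(f^-)^{1/2}$ has the required properties.\e

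\section{Gaps in the basic spectrum}\label{gaps}

Here we prove Proposition~\ref{gap}. Start with any $\beta_0$ as in Section~\ref{eg}. We will replace it by $\beta_0+p$, where $p$ is even and supported in $3/4<|x|<1$. This replaces every $\beta_t$ by $\beta_t+p$.

We first show that $X^--X^+$ does not depend on $p$. In the coordinates $(w,w')$, reflection of an interval replaces its propagator $Y$ by $Y^\vee=\sigma Y^{-1}\sigma$, where now $\sigma={\rm diag}(1,-1)$. This operation interchanges the diagonal entries of $Y$ and keeps the other two.

Let $Y$ and $S$ be the propagators for $\beta_{-1}$ over $[-3/4,3/4]$ and $[-1,-3/4]$. Then $Y-Y^\vee=\gamma(E)\sigma$, with a scalar $\gamma(E)$ independent of $p$. Therefore
$$
X^--X^+=S^\vee(Y-Y^\vee)S=\gamma(E)\,S^\vee\sigma S=\gamma(E)\sigma.
$$
Take $p=0$. The potential $W$ of one bump is smooth and supported in $[-1,1]$. So the WKB expansion gives, with $k=\sqrt E$ and a real phase $\Theta(k)$,
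$$
X^-(E)=\begin{pmatrix}\cos\Theta&k^{-1}\sin\Theta\\-k\sin\Theta&\cos\Theta\end{pmatrix}+O(k^{-\infty}).
$$
Since $\gamma$ is the difference of the diagonal entries of $X^-$, we get $\gamma(E)=O(E^{-\infty})$. Put
$$
k_n=2\pi n/L,\qquad\delta_n=e^{-n}+\sup_{E\geq k_n^2/2}|\gamma(E)|^{1/2}.
$$
Both $E_{2n-1}$ and $E_{2n}$ equal $k_n^2+O(1)$. So the second inequality of Proposition~\ref{gap} holds for every $p$ and all large $n$.

To obtain the first one, fix an even smooth function $\phi\geq0$, $\phi\not\equiv0$, with compact support in $3/4<|x|<1$. Put
$$
p(x)=\phi(x)\sum_{n\geq n_0}t_n\delta_n\cos2k_nx,
$$
where the $t_n$ are independent and uniformly distributed in $[0,1]$. The series converges in $C^\infty$, uniformly in $(t_n)$. If $n_0$ is large, $\beta_0+p$ still satisfies the monotonicity condition of Section~\ref{eg}.

The three numbers $e^{2ik_ns_j}$ are $22$nd roots of unity. Their sum is not zero, since otherwise they would form an equilateral triangle. It takes finitely many values, so its modulus is at least some $c_0>0$. For large $n$, choose a point $x_n$ in the flat interval $[2,4]$ with
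$$
\sum_{j=1}^3\cos2k_n(s_j-x_n)\geq c_0.
$$
Let $\mu_n$ and $\nu_n$ be the Dirichlet and Neumann eigenvalues of (F3), for $f=f^-$ and $m=0$, on $[x_n,x_n+L]$. Then $E_{2n}-E_{2n-1}\geq|\mu_n-\nu_n|$.

These are eigenvalues of $u\mapsto-f^{-1}(fu')'$. Under a variation $\dot\beta$ of $\log f$, such an eigenvalue $E$ has the variation
$$
\dot E=\int\dot\beta\,(u'^2-Eu^2)f\,dx,\qquad\mbox{where }\int u^2f\,dx=1.
$$
We use the standard Sturm--Liouville asymptotics, which are uniform for bounded potentials (see \cite[Chapters 1 and 2]{PT}). In the Dirichlet case, $E=k_n^2+O(1)$, and $w=f^{1/2}u$ satisfies
$$
w=\sqrt{2/L}\,\sin k_n(x-x_n)+O(1/n),\qquad w'=k_n\sqrt{2/L}\,\cos k_n(x-x_n)+O(1).
$$
In the Neumann case, the phase is shifted by $\pi/2$. Hence
$$
(u'^2-Eu^2)f=\pm\frac{2k_n^2}{L}\cos2k_n(x-x_n)+O(n),
$$
with the plus sign for $\mu_n$ and the minus sign for $\nu_n$. Since $\phi$ is even, we obtain
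$$
\frac{\partial(\mu_n-\nu_n)}{\partial t_n}
=\delta_n\Big(\frac{4k_n^2}{L}\sum_{j=1}^3\cos2k_n(s_j-x_n)\int\phi(x)\cos^22k_nx\,dx+O(n)\Big).
$$
For large $n$, this is at least $c_1n^2\delta_n$, with $c_1>0$ independent of all the parameters. By Fubini's theorem, the probability that $|\mu_n-\nu_n|<\delta_n$ is at most $2/(c_1n^2)$. By the Borel--Cantelli lemma, almost surely $E_{2n}-E_{2n-1}\geq\delta_n$ for all large $n$.\e

\noindent{\bf Remark.} The metrics in each of our families are assembled from congruent pieces. Every point of one has a neighborhood isometric to an open subset of any other, although there is no common covering. We do not decide whether isospectral surfaces can differ in this pointwise sense. The construction gives no real analytic examples, and none on the two-sphere.

\end{document}
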